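\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bu}{{\bf u}}
\newcommand{\by}{{\bf y}}
\newcommand{\bz}{{\bf z}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Singular matrices and sparse recovery over arbitrary alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The search for sparse recovery matrices over small alphabets leads to the following question.
Suppose that the entries of a real $m\times m$ matrix are independent and that none of them takes
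any value with probability greater than $p$. How likely is the matrix to be singular?
We prove the bound $(Cp)^{m-1}\log(2/p)$ for all $m\geq2$ and all $p$, where $C$ is an absolute
constant. The exponent $m-1$ is best possible. This establishes a conjecture of Karingula and
Lovett in a sharp form and determines, up to a logarithm, how many singular matrices of a given
size can be formed from $q$ real numbers.
\end{abstract}

\section{Introduction}

In compressed sensing one wants to find a vector ${\bf x}\in\RR^d$ with at most $s$ non-zero
coordinates from the measurements $A{\bf x}$, where $A$ is an $m\times d$ matrix. This is possible
for all such vectors exactly when any $2s$ columns of $A$ are linearly independent. To use only
$m=2s$ measurements we therefore need a matrix without singular $m\times m$ submatrices, and it is
desirable to take its entries from a small alphabet. For the alphabet $\{-k,\dots,k\}$,
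Fukshansky, Needell and Sudakov~\cite{FNS} showed that a random matrix works with $d$ of order
$\sqrt k\,m$. Konyagin and Sudakov~\cite{KS} proved that $d=O(k\sqrt{\log k}\,m)$ is necessary when
$m\geq\log k$ (logarithms are natural unless a base is shown). They expected a random $m\times m$
matrix over this alphabet to be singular with probability $k^{-(1-o(1))m}$ as $k\to\infty$, which
would make their bound nearly tight.

One can ask the same question for any alphabet and any distribution on it. Call a real random
variable $\xi$ {\it $p$-diffuse} if $\PP(\xi=x)\leq p$ for every $x\in\RR$.

\begin{prob}
\label{P1}
Given $m$ and $p$, how large can the singularity probability of an $m\times m$ matrix with
independent $p$-diffuse entries be?
\end{prob}

Most earlier work keeps $p$ fixed and lets $m$ grow. Kahn, Koml\'os and Szemer\'edi~\cite{KKS} proved
the first exponential bound, and Bourgain, Vu and Wood~\cite{BVW} obtained $(p+o(1))^{m/2}$ for a wide
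class of discrete entries. When all entries have one fixed, finitely supported distribution, sharp
results are due to Tikhomirov~\cite{T}, Jain, Sah and Sawhney~\cite{JSS}, and Hu, Song and
Wu~\cite{HSW}. In the generality of Problem~\ref{P1} there is a bound $e^{-\gamma(p)m}$ with
$\gamma(p)>0$ for $p<1$; see \cite{BVW} and the paper of Hunter, Kwan and Sauermann~\cite{HKS}.

Much less is known about the dependence on $p$. For entries uniform in $\{-k,\dots,k\}$,
Katznelson~\cite{Kat} showed that the probability has order $k^{-m}\log k$ when $m\geq2$ is fixed, and
Karingula and Lovett~\cite{KL} bounded it by $k^{-\gamma m}$ for all $k$ and $m$, with an absolute
constant $\gamma>0$. They conjectured the bound $p^{\gamma m}$ for every $p$-diffuse distribution, and
suggested that the entries need not even be identically distributed. For entries uniform in an
arbitrary set of $1/p$ reals, the best estimate we know of is that of Shkredov and
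Shparlinski~\cite{SS}. For fixed $m\geq4$ it is $O(p^{2-2/m})$, so its exponent stays below $2$.
Our main result gives the correct exponent for every $m$.

\begin{thm}
\label{th1}
There is an absolute constant $C$ with the following property. Let $m\geq2$, $0<p\leq1$, and let $A$ be an
$m\times m$ matrix with independent $p$-diffuse entries. Then
$$\PP(\det A=0)\leq (Cp)^{m-1}\log(2/p).$$
\end{thm}

The entries may have different distributions, and nothing is assumed about their moments or their
arithmetic structure. For a lower bound, take entries uniform in $\{2,4,\dots,2^q\}$ with
$q=\lceil1/p\rceil$. For each integer $|t|\leq q/2$ the second row is $2^t$ times the first with
probability at least $(2q)^{-m}$, so $\PP(\det A=0)\geq q(2q)^{-m}\geq(p/8)^{m-1}$. Thus the answer to
Problem~\ref{P1} is $\Theta(p)^{m-1}$ whenever $m\geq\log\log(2/p)$. For smaller $m$ a logarithmic
factor remains, and we do not know whether it can be removed.

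Theorem~\ref{th1} gives $\PP(\det A=0)\leq p^{m/4}$ for all $m$ once $p$ is below an absolute constant.
Together with the bound $e^{-\gamma(p)m}$, this proves the conjecture of Karingula and Lovett, in its
more general version, for all $p$ bounded away from $1$. (Such a restriction is necessary: if each entry
vanishes with probability $p=1-1/m$, then with high probability there is a zero row.) Together with
Katznelson's theorem for bounded $m$, it also confirms the expectation of Konyagin and Sudakov,
uniformly in $m$.

The same argument gives a geometric statement in which the logarithm is needed.

\begin{thm}
\label{th2}
Consider $n+1$ random points in $\RR^n$ all of whose $n(n+1)$ coordinates are independent and $p$-diffuse,
where $0<p\leq1$. They lie on a common hyperplane with probability at most $(Cp)^n\log(2/p)$, where
$C$ is an absolute constant.
\end{thm}

In particular, if $\Sigma$ is a set of $q\geq2$ reals, then $\Sigma^n$ contains at most $C^nq^{n^2}\log q$
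affinely dependent $(n+1)$-tuples. For each fixed $n\geq2$ this order is attained by
$\Sigma=\{1,\dots,q\}$ (see \cite{GGK}). The case $n=2$ is the well-known bound on collinear triples
that follows from the Szemer\'edi--Trotter theorem~\cite{ER}. In higher dimensions, a sharp bound on
rich hyperplanes was proved by Solymosi and T\'oth~\cite{ST} for point sets spread homogeneously in a cube.

Returning to sparse recovery, we find that every alphabet admits wide measurement matrices.

\begin{cor}
\label{cor1}
There is an absolute constant $\gamma>0$ such that, for every set $\Sigma$ of $q\geq2$ reals and
$$2\leq m\leq d\leq\gamma\,qm/(\log q)^{1/(m-1)},$$
some $m\times d$ matrix with entries in $\Sigma$ has no singular $m\times m$ submatrix.
\end{cor}

To see this, take a uniformly random $m\times2d$ matrix over $\Sigma$. The expected number of its singular
$m\times m$ submatrices is at most $(2ed/m)^m(C/q)^{m-1}\log(2q)\leq2ed(2eC\gamma)^{m-1}\leq d$,
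and we can delete a column from each of them. If $\Sigma$ is a geometric progression, then the ratio of
the first two entries of a column takes at most $2q-1$ values, which forces $d\leq(2q-1)(m-1)$. So for
$m\geq\log\log q$ the corollary is optimal up to the value of $\gamma$.

We also obtain information on all values of the determinant.

\begin{cor}
\label{cor2}
Let $m\geq2$ and let $\Sigma$ be a set of $q\geq2$ reals. Among the $m\times m$ matrices over $\Sigma$, at most
$C^mq^{m^2-m+1}\log q$ are singular, and at most $C^mq^{m^2-(m-1)/2}\sqrt{\log q}$ have any given
determinant. The number of distinct determinants is at least $C^{-m}q^{m-1}/\log q$.
\end{cor}

The first claim is a case of Theorem~\ref{th1}. For the others, let $A$ be uniform over $\Sigma$ and obtain
$A'$ by resampling its last row. Then $\det A-\det A'$ is the determinant of a matrix with
independent $1/q$-diffuse entries. Conditioning on the first $m-1$ rows and using convexity, we get
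$$\sum_b\PP(\det A=b)^2\leq\PP(\det A=\det A')\leq(C/q)^{m-1}\log(2q),$$
which implies both claims. For comparison, the bound of \cite{SS} for a given determinant is
$O(q^{m^2-2+2/m})$ for fixed $m\geq4$, and the argument of Arutyunyan~\cite{A} gives
$q^{\Omega(\log m)}$ distinct determinants.

Our proof builds on two known ideas. The first, from \cite{KKS}, is to replace some rows of the
matrix by random vectors that are more likely to fall into a given subspace. The second is to cut a
Cartesian product into cells, few of which meet any one hyperplane; see \cite{ST,SZ,SS}. We choose
the replacement rows from a common cell. Two further steps make this efficient. An argument with
several scales handles the cells in which the points of the subspace are degenerate
(Section~\ref{S3}), and a partition adapted to the gaps of the alphabet avoids the usual loss of a
factor $n$ in the number of cells crossed by a hyperplane of $\RR^n$ (Section~\ref{S4}).
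Below, $C$ denotes absolute constants whose value may change from one occurrence to the next.

\section{Proof of Theorems \ref{th1} and \ref{th2}}

A {\it flat} is a non-empty affine subspace. An {\it $N$-grid} is a product
$\Sigma_1\times\dots\times\Sigma_n$ of $N$-element subsets of $\RR$. Both theorems will be deduced from
the following result, which is proved in the next section. Its point is that the distribution of $R$
does not depend on $V$.

\begin{thm}
\label{th3}
Let $n\geq1$, let $N\geq1$ be a power of two, and let $X$ be uniform on an $N$-grid in $\RR^n$. There is a
random affinely independent subset $R$ of the grid, possibly empty, such that for every flat
$V\neq\RR^n$ with $\rho=\PP(X\in V)>0$ we have
$$\E\big(\one_{R\subset V}\,\rho^{-|R|-1}\big)\geq\frac{N^n}{C^n\log(2N)}.$$
\end{thm}

The reduction to grids uses a standard observation.

\begin{lem}
\label{mix}
For a positive integer $N$, every $1/N$-diffuse distribution is a mixture of uniform distributions on
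$N$-element sets.
\end{lem}

\begin{proof}
Write the variable as $f((\theta+j)/N)$, where $f$ is non-decreasing on $(0,1)$, and $\theta\in(0,1)$ and
$j\in\{0,\dots,N-1\}$ are independent and uniform. The intervals on which $f$ is constant have length at
most $1/N$. Hence, for all but finitely many $\theta$, the $N$ values $f((\theta+j)/N)$ are distinct.
Now condition on $\theta$.
\end{proof}

\begin{lem}
\label{swap}
Let $1\leq l<m$ and let $\bz_1,\dots,\bz_m$ be non-zero vectors spanning $\RR^l$. Let
$\by_i=(\bz_i,X^{(i)})\in\RR^m$, where all coordinates of $X^{(1)},\dots,X^{(m)}$ are independent and
$p$-diffuse. Then $\by_1,\dots,\by_m$ are linearly dependent with probability at most
$C^mp^{m-l}\log(2/p)$.
\end{lem}

\begin{proof}
Put $n=m-l$ and take a power of two $N$ with $1/(2p)<N\leq1/p$. By Lemma~\ref{mix} we may assume that each
$X^{(i)}$ is uniform on an $N$-grid, which may depend on $i$. For a proper subspace $U\subset\RR^m$, let
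$E_U$ be the event that $\by_1,\dots,\by_m$ span $U$. We consider only the finitely many $U$ with
$\PP(E_U)>0$, and assign each of them to an index $i$ for which $\PP(\by_i\in U)$ is largest.

Fix $i$, and let $R$ be given by Theorem~\ref{th3} for $X^{(i)}$ and be independent of $\by_1,\dots,\by_m$. Since
$\bz_i\neq{\bf0}$, the set $\{\bz_i\}\times R$ is linearly independent. For $I\subset\{1,\dots,m\}$ let $U_I$
be the span of this set and the vectors $\by_j$, $j\in I$.

Let $U$ be assigned to $i$, and put $\rho=\PP(\by_i\in U)$ and $V=\{x:(\bz_i,x)\in U\}$. The subspace $U$ is
proper and projects onto $\RR^l$, so it does not contain $\{{\bf0}\}\times\RR^n$. Thus $V\neq\RR^n$.
Suppose that $R\subset V$ and $E_U$ holds. Extending $\{\bz_i\}\times R$ to a basis of $U$, we find $I$ with
$U_I=U$ and $m-|I|\geq|R|+1$. The vectors $\by_j$, $j\notin I$, also lie in $U$. For a fixed $I$ these vectors are
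independent of $U_I$, and each of them lies in $U$ with probability at most $\rho$. Therefore
$$\PP(E_U)\,\one_{R\subset V}\,\rho^{-|R|-1}\leq\sum_I\PP(U_I=U\mid R).$$
Taking expectations gives $\PP(E_U)\leq(C/N)^n\log(2N)\sum_I\PP(U_I=U)$. For each $I$ the probabilities
$\PP(U_I=U)$ add up to at most $1$. Summing over $U$ and then over $i$, we obtain
$\sum_U\PP(E_U)\leq m2^m(C/N)^n\log(2N)$, as required.
\end{proof}

Theorem~\ref{th2} is the case $m=n+1$, $l=1$, $\bz_1=\dots=\bz_m=1$ of this lemma.

To prove Theorem~\ref{th1}, let $B_l$ be the event that some row of $A$ begins with $l$ zeros. Then
$B_0$ always holds and $\PP(B_l)\leq mp^l$. A subspace of dimension at most $l-1$ is parametrized by at
most $l-1$ of the coordinates. Hence, given the first $l-1$ columns, the $l$-th column lies in their span with
probability at most $p^{m-l+1}$. So the event $B$ that for some $l$ this happens together with
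$B_{l-1}$ has probability at most $m^2p^m$.

Outside $B\cup B_{m-1}$ there is an index $1\leq l<m$ such that $B_{l-1}$ holds, $B_l$ fails, and the first
$l$ columns are linearly independent. This event depends only on the first $l$ columns and has
probability at most $mp^{l-1}$. After conditioning on these columns we can apply Lemma~\ref{swap}. Thus
$$\PP(\det A=0)\leq m^2p^m+mp^{m-1}+\sum_{l=1}^{m-1}mp^{l-1}C^mp^{m-l}\log(2/p),$$
and Theorem~\ref{th1} follows. \hfill$\Box$

\section{Proof of Theorem \ref{th3}}
\label{S3}

For $n=1$ we can take $R=\emptyset$, so let $n\geq2$. The idea is as follows. If the grid is cut into $K^n$
equal cells, then a flat of codimension $c$ meets a proportion of roughly $K^{-c}$ of them at most, and its
density in these cells is correspondingly higher. It therefore pays to choose the points of $R$ close to
each other. This stops working when the points of $V$ in a cell concentrate on a smaller flat. We then
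continue with that flat. It supplies fewer independent points, but its density grows faster as the
cells shrink.

We begin by counting the cells that meet a flat.

\begin{lem}
\label{cross}
Let $J_1,\dots,J_n$ be independent random closed intervals, where $J_i$ has finitely many pairwise
disjoint values, each of probability at most $\delta_i$. Then $J_1\times\dots\times J_n$ meets a given flat
$W$ of codimension $c\geq1$ with probability at most $\sum_{|I|=c}\prod_{i\in I}2\delta_i$. This holds for
every $n\geq1$.
\end{lem}

\begin{proof}
We may assume that $\delta_i\leq1$ and, by Lemma~\ref{mix}, that $J_i$ is uniform on
$M_i=\lfloor1/\delta_i\rfloor\geq1/(2\delta_i)$ intervals. Separate these intervals by $M_i-1$ hyperplanes
orthogonal to the $i$-th axis. If one of the hyperplanes contains $W$, then no box meets $W$. Otherwise
they divide $W$ into regions, and different boxes meet different regions. The number of regions of an
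arrangement is at most the number of sets of its hyperplanes with linearly independent normals. (Use
induction: adding a hyperplane creates as many new regions as the earlier ones cut out on it.) So at
most $\sum_{|S|\leq n-c}\prod_{i\in S}(M_i-1)$ boxes meet $W$. After division by $\prod_iM_i$, this is the
probability that at least $c$ of $n$ independent events of probabilities $1/M_i$ occur. The union bound
finishes the proof.
\end{proof}

Let $\Sigma_1\times\dots\times\Sigma_n$ be our grid. We work in the space
$\Omega=\prod_{i=1}^n(\Sigma_i\times[0,1])$ with the uniform measure $\PP$. We write $(X_i,\theta_i)$ for the
$i$-th component of $\omega\in\Omega$, and $X=(X_1,\dots,X_n)$. A {\it cell} is a set $Q=\prod_iQ_i$ of positive
measure with $Q_i\subset\Sigma_i\times[0,1]$. It {\it meets} a flat $W$ if $X(\omega)\in W$ for some
$\omega\in Q$. The variables $X_i$ remain independent when conditioned on a cell. We call $Q$
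{\it $K$-spread} if for every non-empty $I\subset\{1,\dots,n\}$
$$\prod_{i\in I}\max_x\PP(X_i=x\mid Q)\leq\left(200\Big(\frac n{|I|}\Big)^3\frac KN\right)^{|I|}.$$
For a power of two $1\leq M\leq N$, split each $\Sigma_i$ into $M$ {\it runs} of $N/M$ consecutive elements.
This gives a partition $\cD_M$ of $\Omega$ into $M^n$ cells. If $Q$ is $K$-spread and $W$ has codimension $c$,
then by Lemma~\ref{cross} and $\binom nc\leq(en/c)^c$ the sets $Q\cap D$, $D\in\cD_M$, that meet $W$ have total
measure at most
\begin{equation}
\label{e1}
\left(2^{11}\Big(\frac nc\Big)^4\frac KM\right)^c\PP(Q).
\end{equation}
We write $\cP\vee\cD_M$ for the common refinement of two partitions, and $\cP(\omega)$ for the part of $\cP$
containing $\omega$. The next result is proved in Section~\ref{S4}. It is essential that $C_0$ does not depend
on $n$.

\begin{thm}
\label{th4}
For every real $1\leq K\leq N$ there is a finite partition $\cP_K$ of $\Omega$ with the following properties.
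\begin{enumerate}
\item[(i)] Its parts are $K$-spread cells. If $M$ is a power of two and $K\leq M\leq N$, then the parts of
$\cP_K\vee\cD_M$ are $M$-spread cells.
\item[(ii)] For every hyperplane $H$ and $0<\eps\leq1$ there is a union $T$ of parts of $\cP_K$ such that
$\PP(T)\leq C_0/(\eps K)$ and $\PP(T\mid X=x)\geq1-\eps$ for every grid point $x\in H$. Here $C_0$ is an
absolute constant.
\end{enumerate}
\end{thm}

\medskip
\noindent{\bf Construction of $R$.}
Put $c_0=2$, $c_1=\lfloor n/3\rfloor+2$, $c_2=\max(c_1,n-2)$ and $c_3=n$. This sequence is non-decreasing and
satisfies $(n-c_i+2)c_{i-1}\geq6n/5$ for $i=1,2,3$. (For $n\geq5$ use $c_2=n-2$; the cases $n=2,3,4$ are
checked directly.) Equivalently,
\begin{equation}
\label{e2}
(n-c_i+1)c_{i-1}\geq n-c_{i-1}+n/5.
\end{equation}
Let $\eta_j=(j+1)^{-5}/100$ for $j\geq0$. Let $\cC$ be the set of powers of two in $[2,n]$, and for
$2\leq j\leq n$ let $\bar j$ be the element of $\cC$ with $j/2<\bar j\leq j$.

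Given a power of two $1\leq K_0\leq N$, for integers $s\geq-1$ and $c\in\cC$ we put
$$K_s=2^{-s}K_0,\qquad K_{s,c}=2^{-11}(c/n)^{10}K_s.$$
The pair $(s,c)$ is {\it active} if $s\geq0$ and $K_{s,c}\geq1$. For an active pair and an integer $u\geq0$ with
$2^uK_s\leq N$ let
$$\cP_{s,c}=\cP_{K_{s,c}},\qquad\cQ_{s,c,u}=\cP_{s,c}\vee\cD_{2^uK_s}.$$
A sequence $\bu=(u_1,\dots,u_i)$ of $1\leq i\leq3$ non-negative integers with sum $|\bu|$ is {\it admissible}
for $s$ if $2^{|\bu|}K_s\leq N$.

A {\it plan} is a tuple $(K_0,s,c,\bu)$ in which either $(s,c)$ is active and $\bu=(u_1,u_2,u_3)$ is admissible,
or $s=-1$, $c=2$ and $\bu=(0,0,0)$. Its {\it weight} is $\eta=\eta_{s+|\bu|+1}$. A plan treats each index
$2\leq j\leq n$ as follows. If there is $i\in\{1,2,3\}$ with $c_i\leq j$ and $u_i\geq1$, we call the largest such
$i$ the {\it type} of $j$ and put $\cR_j=\cQ_{s,c,u_1+\dots+u_i-1}$. Otherwise $j$ has type $0$. In this case we
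put $\cR_j=\cP_{s+1,\bar j}$ if $(s+1,\bar j)$ is active, and {\it skip} $j$ if it is not.

Since $\sum_j(j+1)^3\eta_j<1$, there is a distribution on plans under which every plan of weight $\eta$ has
probability at least $\eta/(n\log_2(2N))$. Choose a plan from this distribution and, independently, a uniform
point $\omega\in\Omega$. For each $j$ that is not skipped, independently choose a uniform point $\omega_j$ of the
cell $\cR_j(\omega)$. If $X(\omega)$ and all the $X(\omega_j)$ form an affinely independent family, let $R$ consist
of these points. Otherwise let $R=\emptyset$.

Now fix $V$ and $\rho$ as in the theorem, and let $\Omega_V=\{\omega:X(\omega)\in V\}$. For a cell $Q$ and
$2\leq c\leq n$, fix a flat $W_c(Q)$ of codimension $c$ that minimizes $\PP(X\in V\setminus W\mid Q)$, and put
$$g_c(Q)=\rho^{-1}\PP\big(X\in V\setminus W_c(Q)\mid Q\big).$$
Note that $g_c(Q)$ is non-decreasing in $c$. The {\it gain} of a plan at $\omega$ is
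$\Gamma=\prod_jg_j(\cR_j(\omega))$, where skipped indices contribute the factor $1$.

Given the plan and $\omega\in\Omega_V$, reveal the points $\omega_j$ in the order $j=n,n-1,\dots,2$. Before step $j$
we have at most $n-j+1$ grid points, and they lie in a flat of codimension $j$. So $X(\omega_j)$ lies in $V$ but
outside their affine hull with probability at least $\rho g_j(\cR_j(\omega))$. Hence the conditional expectation
of $\one_{R\subset V}\rho^{-|R|-1}$ is at least $\rho^{-2}\Gamma$. To prove the theorem it is therefore enough to
find a subset of $\Omega_V$ of measure at least $\rho/2$, at each point of which some plan satisfies
\begin{equation}
\label{e3}
\eta\,\Gamma\geq C^{-n}\rho N^n.
\end{equation}

\medskip
\noindent{\bf Removing exceptional points.}
The flat $V$ contains $\rho N^n$ grid points, and $1\leq\rho N^n\leq N^{n-1}$. From now on $K_0\in[1,N]$ is the
power of two with
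\begin{equation}
\label{e4}
K_0^{n-1}\leq\rho N^n<(2K_0)^{n-1}.
\end{equation}
We say that $\omega$ is {\it $c$-trapped} in a partition $\cP$ if $X(\omega)\in W_c(\cP(\omega))$. In a cell $Q\in\cP$, the
points of $\Omega_V$ that are not $c$-trapped have measure $\rho g_c(Q)\PP(Q)$. Thus for any union $T$ of cells of
$\cP$ and any $G>0$,
\begin{equation}
\label{e5}
\PP\big(\omega\in T\cap\Omega_V:\ \omega\text{ is not $c$-trapped in $\cP$ and }g_c(\cP(\omega))<G\big)
\leq G\rho\,\PP(T).
\end{equation}

Fix a hyperplane $H\supset V$. For an active pair $(s,c)$, let $T_{s,c}$ be the set given by
Theorem~\ref{th4}(ii) for $\cP_{s,c}$, $H$ and $\eps_{s,c}=\eta_sc/n$. For admissible $\bu$ we define a union
$T_{s,c,\bu}$ of cells of $\cQ_{s,c,|\bu|}$ recursively. If $\bu=(u_1)$, then in every cell $Q\in\cP_{s,c}$ contained in
$T_{s,c}$ we take the cells that meet $W_c(Q)$. If $\bu=(\bu',u_i)$ with $i\geq2$, then in every cell
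$Q\in\cQ_{s,c,|\bu'|}$ contained in $T_{s,c,\bu'}$ we take the cells that meet $W_{c_{i-1}}(Q)$.

We have $\PP(T_{s,c})\leq2^{11}C_0(n/c)^{11}/(\eta_sK_s)$. By \eqref{e1} and Theorem~\ref{th4}(i), the first step of
the recursion multiplies the measure by at most
$$\big((c/n)^62^{-u_1}\big)^c\leq(c/n)^{12}2^{-c_0u_1},$$
and step $i\geq2$ multiplies it by at most $C^n2^{-c_{i-1}u_i}$. So there is an absolute constant $C_1$ such that
for $\bu=(u_1,\dots,u_i)$
\begin{equation}
\label{e6}
\PP(T_{s,c,\bu})\leq\frac c{n\,G_{s,\bu}},\qquad\text{where}\quad
G_{s,\bu}=C_1^{-1-(i-1)n}\,\eta_sK_s\,2^{c_0u_1+\dots+c_{i-1}u_i}.
\end{equation}

For every active pair $(s,c)$ we remove the following points from $\Omega_V$.
\begin{enumerate}
\item[(a)] The points outside $T_{s,c}$, and the points of $T_{s,c}$ that are not $c$-trapped in $\cP_{s,c}$ and satisfy
$g_c(\cP_{s,c}(\omega))<\eps_{s,c}^2K_{s,c}/C_0$.
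\item[(b)] For each admissible $\bu=(u_1,\dots,u_i)$, the points of $T_{s,c,\bu}$ that are not $c_i$-trapped in
$\cQ_{s,c,|\bu|}$ and satisfy $g_{c_i}(\cQ_{s,c,|\bu|}(\omega))<\eta_{s+|\bu|}G_{s,\bu}$.
\item[(c)] For each admissible $\bu$ of length $3$, the set $F_{s,c,\bu}$ of all points of $T_{s,c,\bu}$ that are
$n$-trapped in $\cQ_{s,c,|\bu|}$, provided that $\PP(F_{s,c,\bu})\leq\eta_{s+|\bu|}\rho c/n$.
\end{enumerate}
By Theorem~\ref{th4}(ii) and \eqref{e5}, the points in (a) have measure at most $2\eta_s\rho c/n$. Each set in (b) has
measure at most $\eta_{s+|\bu|}\rho c/n$ by \eqref{e5} and \eqref{e6}, and so does each set removed in (c).
As $\sum_{c\in\cC}c/n\leq2$, the total measure removed is at most
$$2\rho\sum_{j\geq0}\big(2+4(j+1)^3\big)\eta_j<\rho/2.$$

\medskip
\noindent{\bf Choice of the plan.}
Let $\omega\in\Omega_V$ be a point that was not removed. If there is no active pair $(s,c)$ for which $\omega$ is
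$c$-trapped in $\cP_{s,c}$, we take the plan with $s=-1$. Otherwise we take such a pair with $s$ as large as
possible. For $i=1,2,3$ in turn, we then let $u_i\geq0$ be the least integer for which $\omega$ is $c_i$-trapped in
$\cQ_{s,c,u_1+\dots+u_i}$. It exists because, when $2^uK_s=N$, the vector $X$ is constant on
$\cQ_{s,c,u}(\omega)$ and its value lies in $V$, so every minimizing flat contains this value. By induction on $i$,
\begin{equation}
\label{e7}
\omega\in T_{s,c,(u_1,\dots,u_{i-1},u)}\quad\text{whenever $(u_1,\dots,u_{i-1},u)$ is admissible.}
\end{equation}
We show that the plan $(K_0,s,c,\bu)$, of weight $\eta=\eta_{s+|\bu|+1}$, satisfies \eqref{e3}.

First we bound $\rho$ from above. Let $s\geq0$. Then $\omega\in F_{s,c,\bu}$, so this set was not removed in (c). A flat of
codimension $n$ is a point, and the cells of $\cQ_{s,c,|\bu|}$ are $2^{|\bu|}K_s$-spread. Therefore
$$\eta_{s+|\bu|}\,\rho\,\frac cn<\PP(F_{s,c,\bu})\leq\frac c{n\,G_{s,\bu}}\left(\frac{200\cdot2^{|\bu|}K_s}N\right)^n,$$
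which gives
\begin{equation}
\label{e8}
\rho N^n\leq C^n\eta^{-2}K_s^{n-1}\,2^{\sum_{i=1}^3(n-c_{i-1})u_i}.
\end{equation}
By \eqref{e4} this also holds for $s=-1$. Combining \eqref{e8} with $\rho N^n\geq(2^sK_s)^{n-1}$ and taking
$(n-1)$-th roots, we get $2^s\leq C(s+|\bu|+2)^{10}2^{|\bu|}$. Hence $s\leq2|\bu|+C$. So $1/\eta$ is bounded by a fixed
polynomial in $|\bu|$, and
\begin{equation}
\label{e9}
\eta^42^{|\bu|/5}\geq1/C.
\end{equation}

Next we bound $\Gamma$ from below. Let $j$ have type $0$. If $j$ is not skipped, then by the choice of $s$ the point
$\omega$ is not $\bar j$-trapped in $\cR_j=\cP_{s+1,\bar j}$. Since $\omega$ was not removed in (a),
$$g_j(\cR_j(\omega))\geq g_{\bar j}(\cR_j(\omega))\geq\eps_{s+1,\bar j}^2K_{s+1,\bar j}/C_0\geq C^{-1}\eta^2(j/n)^{12}K_s.$$
If $j$ is skipped, its factor is $1>K_{s+1,\bar j}$, so the same lower bound holds. Now let $j$ have type $i\geq1$.
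By the minimality of $u_i$, the point $\omega$ is not $c_i$-trapped in $\cR_j$. Using \eqref{e7} with $u=u_i-1$, and the
fact that $\omega$ was not removed in (b), we obtain
$$g_j(\cR_j(\omega))\geq g_{c_i}(\cR_j(\omega))\geq C^{-1-(i-1)n}\,\eta^2K_s\,2^{c_0u_1+\dots+c_{i-1}u_i}.$$
Here the factor $2^{-c_{i-1}}$ was absorbed in the constant, as $c_{i-1}\leq2+(i-1)n$.

For every type, including type $0$, the exponent of $2$ in these bounds is the sum of $c_{l-1}u_l$ over those
$l\in\{1,2,3\}$ with $c_l\leq j$. At most three indices have type $2$ or $3$, because $c_2\geq n-2$. Also
$\prod_{j=2}^n(j/n)\geq e^{-n}$. Multiplying over $j$ and applying \eqref{e2}, \eqref{e8} and \eqref{e9}, we find that
\begin{align*}
\eta\,\Gamma&\geq C^{-n}\eta^{2n-1}K_s^{n-1}\,2^{\sum_{i=1}^3(n-c_i+1)c_{i-1}u_i}\\
&\geq C^{-n}\eta^{2n+1}2^{n|\bu|/5}\rho N^n\geq C^{-n}\big(\eta^42^{|\bu|/5}\big)^n\rho N^n\geq C^{-n}\rho N^n.
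\end{align*}
This is \eqref{e3}, and Theorem~\ref{th3} follows. \hfill$\Box$

\section{Proof of Theorem \ref{th4}}
\label{S4}

We use the following consequence of theorems of Rogozin and Ball (see \cite[Theorem 1.2]{RV}). If
$\zeta_i$ are independent real random variables with densities at most $\delta$, and $\sum_i\alpha_i^2=1$, then
$\sum_i\alpha_i\zeta_i$ has density at most $\sqrt2\,\delta$. It implies a version of Kesten's inequality~\cite{Kes}.

\begin{lem}
\label{kes}
Let $\xi_1,\dots,\xi_n$ be independent, let $w_i\geq0$, and suppose that $w=(\sum_iw_i^2)^{1/2}>0$. Assume that,
whenever $w_i>0$, every closed interval of length $w_i$ contains $\xi_i$ with probability at most $\delta$. Then
$\PP(|\sum_i\xi_i-\beta|\leq\tau)\leq4\delta(1+\tau/w)$ for all $\beta\in\RR$ and $\tau\geq0$.
\end{lem}

\begin{proof}
By conditioning we may assume that all $w_i$ are positive. Take further independent variables $\lambda_i$,
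uniform in $[-1/2,1/2]$. Then $\zeta_i=\xi_i/w_i+\lambda_i$ has density at most $\delta$, and
$|\sum_iw_i\lambda_i|\leq w$ with probability at least $11/12$. So the probability in question is at most
$\frac{12}{11}\PP(|\sum_iw_i\zeta_i-\beta|\leq\tau+w)\leq\frac{12}{11}\cdot2\sqrt2\,\delta(1+\tau/w)$.
\end{proof}

If $K<2$ we take $\cP_K=\{\Omega\}$. Otherwise let $L$ be the power of two with $K/4<L\leq K/2$, and let
$h=\log_2(N/(2L))$. Split $\Sigma_i$ into $2L$ equal runs, called the {\it pieces of level $0$}. Given the $2L$ pieces of
level $a<h$, we {\it retire} $L$ of them with the smallest diameters, and halve each of the others to get the $2L$
pieces of level $a+1$. The pieces of level $h$ are single points, and we retire all of them. Let $r_{i,a}$ be the
largest diameter of a piece of $\Sigma_i$ retired at level $a$. Thus $r_{i,h}=0$, and we also put $r_{i,-1}=0$.

Let $a_i$ be the level of the retired piece containing $X_i$, and let $\ba=(a_1,\dots,a_n)$. The variables $a_i$ are
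independent and satisfy
\begin{equation}
\label{e10}
\PP(a_i>a)\leq2^{-a-1}\quad(a\geq0),\qquad\PP(a_i=a)\leq2\,\PP(a_i=a+1)\quad(0\leq a<h).
\end{equation}
To keep the cells spread, we stop subdividing when too many coordinates have high levels. Let $b$ be the
least integer $j\geq0$ with $|\{i:a_i>j\}|>n2^{-j/3}$, and let $b=\infty$ if there is none. The mean and the variance
of $|\{i:a_i>j\}|$ are at most $n2^{-j-1}$. So by Chebyshev's inequality
\begin{equation}
\label{e11}
\PP(b<\infty)\leq\sum_{j\geq0}\frac{n2^{-j-1}}{(n2^{-j/3}/2)^2}\leq\frac{10}n.
\end{equation}

Let $J_i$ be the piece of level $a_i'=\min(a_i,b)$ that contains $X_i$. Let $y_i$ and $\ell_i$ be the midpoint and the
length of its convex hull $[J_i]$. We round $X_i$ at random by setting $Z_i=y_i+\sigma_i\ell_i$, where
$$\sigma_i=1\quad\text{if}\quad\theta_i\leq\frac12+\frac{X_i-y_i}{2\ell_i},\qquad\sigma_i=-1\quad\text{otherwise}$$
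(the last fraction is $0$ if $\ell_i=0$). Given $X$, the signs are independent and take each value with probability
between $1/4$ and $3/4$, and $Z_i$ has mean $X_i$ and variance at most $\ell_i^2$.

We define $\cP_K$ to be the partition of $\Omega$ according to the values of $J_1,\dots,J_n$ and
$\sigma_1,\dots,\sigma_n$. Moving $X$ within $J_1\times\dots\times J_n$ does not change the numbers $\min(a_i,b+1)$, and
so changes neither $b$ nor the pieces $J_i$. Hence the parts of $\cP_K$ are cells.

\medskip
We first verify (i). On each cell we have $|\{i:a_i'>j\}|\leq n2^{-j/3}$ for all $j\geq0$. Therefore, if $|I|=c$, then
$$\sum_{i\in I}a_i'\leq\sum_{j\geq0}\min(c,n2^{-j/3})\leq3c\log_2(n/c)+6c.$$
Given the cell, the probabilities of the values of $X_i$ in $J_i$ differ by a factor of at most $3$. So each is at
most $3/|J_i|\leq3\cdot2^{a_i'}K/N$. Since $3\cdot2^6<200$, the cell is $K$-spread. A run of $\cD_M$ that intersects $J_i$
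either contains it or is contained in it. For $M\geq K$ their intersection thus has at least $2^{-a_i'}N/M$ elements,
and the same computation shows that the parts of $\cP_K\vee\cD_M$ are $M$-spread cells.

\medskip
Now we verify (ii). Let $H=\{x:v\cdot x=\beta\}$ with $v\neq0$. We put into $T$ all cells with $b<\infty$ that meet $H$.
The event $b=j$ is determined by the numbers $\min(a_i,j+1)$. Given these numbers, the pieces $J_i$ are independent,
and each is uniform on $L$ or $2L$ pieces with disjoint convex hulls. By Lemma~\ref{cross} and \eqref{e11}, these
cells have total measure at most $(10/n)(2n/L)=20/L$.

To deal with the cells on which $b=\infty$, put
$$W_i=|v_i|\,r_{i,a_i},\qquad w_i=|v_i|\,r_{i,a_i-1},\qquad w=\Big(\sum_iw_i^2\Big)^{1/2}.$$
On these cells $W_i\geq|v_i|\ell_i$, so the $W_i$ control the rounding error. The $w_i$ control the spread of $v\cdot X$.
Indeed, given $a_i=a\geq1$, the variable $X_i$ lies in one of the $L$ unretired pieces of level $a-1$. Each of these has
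diameter at least $r_{i,a-1}$ and conditional probability at most $2/L$, and a closed interval of length $r_{i,a-1}$
meets at most two of them. So if $w>0$, Lemma~\ref{kes} gives
\begin{equation}
\label{e12}
\PP\big(|v\cdot X-\beta|\leq\tau\mid\ba\big)\leq\frac{16}L\Big(1+\frac\tau w\Big)\qquad\text{for all }\tau\geq0.
\end{equation}

We claim that, after a few coordinates are set aside, the rounding error is not much larger than $w$.
More precisely, there are numbers $t,Y\geq0$ and a set $S\subset\{1,\dots,n\}$, all determined by $\ba$, such that
\begin{equation}
\label{e13}
t\leq w,\qquad S=\{i:W_i>t\},\qquad|S|\leq Y,\qquad\sum_{i\notin S}W_i^2\leq Yt^2,\qquad\E Y\leq C.
\end{equation}
To prove this, let $\phi_t(u)=\min(1,u^2/t^2)$ for $t>0$, and let $\phi_0(u)=\one_{u>0}$. Since the $w_i$ take finitely many
values, $\Phi(t)=\sum_i\E\phi_t(w_i)$ is continuous on $[0,\infty)$ and tends to $0$. For $j\geq1$ let $t_j$ be the least
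$t\geq0$ with $\Phi(t)\leq j$. Then $t_n=0$, and $\Phi(t_j)=j$ whenever $t_j>0$. Let $\nu$ be the least $j\geq1$ with $t_j\leq w$.

If $\nu>j\geq1$, then $t_j>0$ and $\sum_i\phi_{t_j}(w_i)<1$. This is a sum of independent variables in $[0,1]$ with total
mean $j$. Using $e^{-u}\leq1-u/2$ on $[0,1]$ and Markov's inequality, we get $\PP(\nu>j)\leq e^{1-j/2}$, which also holds
for $j=0$. Next put $Y_j=\sum_i\phi_{t_j}(W_i)$. By \eqref{e10} and $r_{i,h}=0$ we have $\E Y_j\leq2\Phi(t_j)\leq2j$, and by
independence $\E Y_j^2\leq6j^2$. Take $t=t_\nu$ and $Y=Y_\nu$. The bounds on $t$, $|S|$ and $\sum_{i\notin S}W_i^2$ in
\eqref{e13} hold by definition, and by the Cauchy--Schwarz inequality
$$\E Y\leq\sum_{j\geq1}\big(\E Y_j^2\cdot\PP(\nu>j-1)\big)^{1/2}\leq C.$$
This proves the claim.

Let $\tau=t\sqrt{Y/\eps}$. On a cell with $b=\infty$, both $\tau$ and the interval
$$\Delta=\sum_{i\in S}v_i[J_i]+\sum_{i\notin S}v_iZ_i$$
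are constant. We put such a cell into $T$ if $\Delta$ intersects $[\beta-\tau,\beta+\tau]$. The interval $\Delta$ contains
$v\cdot X+D$, where $D=\sum_{i\notin S}v_i(Z_i-X_i)$. Given a value of $X$ with $b=\infty$, the variable $D$ has mean $0$ and
variance at most $Yt^2=\eps\tau^2$. So $|D|\leq\tau$ with probability at least $1-\eps$. Hence
$\PP(T\mid X=x)\geq1-\eps$ for every grid point $x\in H$ with $b=\infty$. For the other grid points of $H$ this
probability is $1$.

It remains to bound $\PP(T)$. Condition on a value of $\ba$ with $b=\infty$. If $\omega\in T$, then either $S\neq\emptyset$ and
$\Delta$ contains one of the points $\beta\pm\tau$, or $\Delta\subset[\beta-\tau,\beta+\tau]$. For the first case, fix the values
$Z_i$, $i\notin S$, and note that $v_i\neq0$ for $i\in S$. Lemma~\ref{cross}, applied to two hyperplanes in $\RR^S$, shows
that this case has probability at most $4|S|/L\leq4Y/L$.

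In the second case $|v\cdot X+D-\beta|\leq\tau$. If $\tau=0$, then $D=0$ and $X\in H$, and the unconditional probability of
the event $X\in H$ is at most $1/N$. Let $\tau>0$, so that $w\geq t>0$. Given a value of $X$ with
$|v\cdot X-\beta|\geq2^j\tau$, where $j\geq1$, this case has probability at most $(2^j-1)^{-2}\leq4^{1-j}$ by Chebyshev's
inequality. By \eqref{e12}, its probability given $\ba$ is thus at most
$$\sum_{j\geq0}4^{1-j}\,\PP\big(|v\cdot X-\beta|\leq2^{j+1}\tau\mid\ba\big)\leq\frac CL\Big(1+\frac\tau w\Big)
\leq\frac CL\Big(1+\sqrt{Y/\eps}\Big).$$
Averaging over $\ba$ and using \eqref{e13}, we conclude that
$$\PP(T)\leq\frac{20}L+\frac1N+\frac CL\,\E\Big(1+Y+\sqrt{Y/\eps}\Big)\leq\frac{C_0}{\eps K}$$
for an absolute constant $C_0$. Theorem~\ref{th4} is proved. \hfill$\Box$

\end{document}
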